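\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\Zp}{\widehat{\mathbb Z}_p}
\newcommand{\CC}{\mathcal C}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CE}{\mathcal E}
\let\epsilon\varepsilon
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Finite groups of homeomorphisms of spheres]{Finite subgroups of the homeomorphism group of a sphere need not be almost soluble}
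\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The topological form of the revised Ghys conjecture asserts that the finite groups of homeomorphisms of a compact manifold have nilpotent subgroups of bounded index. We show that it fails for spheres. There is a single sphere on which all the affine groups $\Aff(\BF_p)$ act effectively, and so do the simple groups $\PSL(2,p)$ for all primes $p\equiv\pm3\pmod 8$, $p>3$. Thus Jordan's theorem, which holds for smooth actions on spheres, has no abelian, nilpotent or soluble analogue for continuous ones.

The construction rests on mod $p$ cohomology manifolds with symmetries which multiply the orientation by an arbitrary element of $\BF_p^\times$. Our result contradicts a theorem stated by Csik\'os, Pyber and Szab\'o, and we identify the step of their proof which fails for wild actions. The smooth conjecture is not affected.
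\end{abstract}

\maketitle

\section{Introduction}

Finite linear groups of a given degree are close to being abelian.

\begin{thm}[Jordan]
For every $d$ there is a number $J(d)$ such that each finite subgroup of $\GL(d,\BC)$ has an abelian normal subgroup of index at most $J(d)$.
\end{thm}

This may be read as a statement about linear actions on spheres, and Feit and Zimmermann asked whether linearity is needed. For smooth actions it is not. Guazzi and Zimmermann \cite{GZ} showed that only finitely many non-abelian finite simple groups act smoothly on a given sphere, and Mundet i Riera \cite{M19} proved the full analogue of Jordan's theorem.

Ghys raised the same question for all compact manifolds. After Csik\'os, Pyber and Szab\'o \cite{CPS14} had answered it in the negative for $T^2\times S^2$, he proposed to replace abelian groups with nilpotent ones. Fisher \cite{Fisher} had already pointed to continuous actions as the natural setting for the problem. In that setting the revised conjecture reads as follows.

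\begin{conj}[Ghys, topological form]\label{conj}
For every compact topological manifold $M$, the finite subgroups of $\Homeo(M)$ have nilpotent subgroups of uniformly bounded index.
\end{conj}

This statement is Theorem~1.3 of \cite{CPS}. From the results of that paper, Mundet i Riera \cite{M22} deduced Jordan's theorem for the homeomorphism groups of spheres and Euclidean spaces. Our main result shows that these statements are false.

\begin{thm}\label{thm:main}
Let $p>100$ be a prime.
\begin{enumerate}[\indent(a)]
\item The group $\Aff(\BF_p)=\BF_p\rtimes\BF_p^\times$ acts effectively by homeomorphisms on $\BR^{549}$, and hence on $S^{549}$.
\item If $p\equiv\pm3\pmod 8$, then $\PSL(2,p)$ acts effectively by homeomorphisms on $S^{2171}$.
\end{enumerate}
\end{thm}

What matters is that the dimensions do not depend on $p$; we have not tried to make them small. The finitely many smaller primes can be included by passing to a larger sphere. A nilpotent subgroup of $\Aff(\BF_p)$ has index at least $p-1$, and a proper subgroup of $\PSL(2,p)$ has index at least $p$. Taking suspensions and cones, we obtain the following.

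\begin{cor}
Conjecture~\ref{conj} is false. For all large $d$, the groups $\Homeo(S^d)$ and $\Homeo(\BR^d)$ contain infinitely many pairwise non-isomorphic non-abelian finite simple groups. Their finite subgroups do not have soluble subgroups of bounded index.
\end{cor}

Let us locate the conflict with \cite{CPS}. Suppose that $\BZ/p\rtimes H$ acts on a $d$-manifold $M$, that $H$ acts on $\BZ/p$ through a character $\lambda$, and that $H$ preserves a component $F$ of $M^{\BZ/p}$, which is a mod $p$ cohomology $k$-manifold. The proof of \cite[Lemma~6.10]{CPS} concludes that $\lambda^{\lceil (d-k)/2\rceil}=1$. It uses the isomorphism of \cite[Proposition~4.7]{CPS} between the orientation sheaf of $F$ and the restriction of that of $M$. That isomorphism is natural for maps which \emph{commute} with $\BZ/p$, but it is applied to maps which only \emph{normalize} $\BZ/p$. The conclusion already fails for the dihedral group acting on the plane, where $d=2$, $k=0$ and $\lambda$ has order two.

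The correct conclusion is that $\lambda^{(d-k)/2}$ is the ratio of the orientation characters of $M$ and $F$. For a smooth or locally linear action this ratio is a sign, and the oversight costs only a factor of two in the index. Our examples therefore say nothing against the conjecture of Ghys for diffeomorphisms. For wild actions, however, the orientation character of $F$ need not be a sign.

\begin{thm}\label{thm:exotic}
Let $p>100$ be a prime, $H$ a cyclic group of order $p-1$, and $w\colon H\to\BF_p^\times$ any character. There is an orientable, $\BF_p$-acyclic cohomology $18$-manifold over $\BF_p$, of covering dimension at most $19$, on which $H$ acts freely with orientation character $w$.
\end{thm}

The actions in Theorem~\ref{thm:main}(a) violate \cite[Lemma~6.1]{CPS}, which is the source of the results of \cite{M22} quoted above. The bound of \cite{CMPS} on the rank of a finite group acting on a manifold is independent of that lemma. For simple groups it may be the only restriction.

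\begin{question}
Given $r$, is there a sphere on which $\PSL(r,p)$ acts effectively for every prime $p$?
\end{question}

Several ideas in the proof have earlier sources. In $p$-adic homotopy theory, symmetries whose degree is a root of unity go back to Sullivan \cite{Sullivan}. Constructing an action from a prescribed fixed point set is the converse Smith theory of Jones \cite{Jones}. Limits of $UV^1$ maps were used to build homology manifolds by Bryant, Ferry, Mio and Weinberger \cite{BFMW}, and acyclic quotient maps were used to kill surgery invariants by Dranishnikov, Ferry and Weinberger \cite{DFW}. Our surgery arguments adapt the homology surgery of Cappell and Shaneson \cite{CS} and the modified surgery of Kreck \cite{Kreck} to the controlled setting of Ferry and Pedersen \cite{FP}. Zimmermann \cite{Zim} used double suspensions to find, for each $d>5$, a finite group which acts on $S^d$ but does not embed in $\mathrm O(d+1)$.

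\subsection*{Scheme of the proof of Theorem~\ref{thm:main}}

In Section~\ref{sec:sphere} we construct a quotient $B$ of $S^6$ which is a cohomology sphere mod $p$, locally as well as globally, but is acyclic over $\BZ[1/p]$. Its fundamental classes form a copy of the $p$-adic integers rather than of $\BZ$.

In Section~\ref{sec:exotic} we show that each of these fundamental classes bounds a mod $p$ homology disc whose interior is a smooth manifold. The surgery obstruction is $2$-primary, so it vanishes over $B$. Gluing two such discs, we obtain a space in which the orientation changes by a prescribed $p$-adic unit as one crosses $B$. This gives homeomorphisms of any degree in $\Zp^\times$, and then Theorem~\ref{thm:exotic}.

In Section~\ref{sec:fixed} we surround a space $F$ of this kind by a smooth manifold with a free action of $\Aff(\BF_p)$, so that the union is a topological manifold. The orientation character of $F$ cancels the character by which $\BF_p^\times$ acts on the homology of a lens space. This makes the surgery kernel projective, and the obstruction group is again zero.

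In Section~\ref{sec:main} we attach handles away from $F$ to obtain a Euclidean space. To pass to $\PSL(2,p)$, we thicken an acyclic $2$-complex of Oliver and Segev, using our action at the vertices fixed by Borel subgroups and linear actions at the others.

\section{Preliminaries in topology}\label{sec:prelim}

Throughout, $p>100$ is a prime, $m=p-1$, and $\Zp$ is the ring of $p$-adic integers. We write $\dim$ for covering dimension and $X^+$ for the one-point compactification. Cohomology is sheaf cohomology. Coefficients are in $\BF_p$ unless indicated, and this applies also to the word \emph{acyclic} when it is used for spaces.

\subsection{Cohomology manifolds}

Let $X$ be locally compact, separable and metrizable, and let $R$ be $\BZ$ or $\BF_p$. The \emph{local cohomology} of $X$ at $x$ is the inverse system $H^*_c(O;R)$, where $O$ runs over the open neighbourhoods of $x$. We call $X$ an \emph{$R$-manifold of formal dimension $k$} if $\dim X<\infty$ and the local cohomology at each point is pro-isomorphic to $R$ in degree $k$ and pro-zero in the other degrees.

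These are the cohomology manifolds of \cite{Borel,Bredon}; local orientability is automatic \cite{Bredon69}. They are cohomologically locally connected, and products of them are again $R$-manifolds. A connected $\BF_p$-manifold is orientable if and only if $H^k_c(X)\neq0$, and then $H^i(X)\cong H_c^{k-i}(X)^*$. The \emph{orientation character} of a group acting on it is the character of the line $H^k_c(X)^*$.

An \emph{$\BF_p$-sphere} is a compact $\BF_p$-manifold $X$ of formal dimension $k\ge2$ with the cohomology of $S^k$. Bockstein sequences show that $\widetilde H^*(X;\BZ/p^\infty)$ is $\BZ/p^\infty$, concentrated in degree $k$. A homeomorphism of $X$ acts on this group by a unit of $\Zp$, its \emph{degree}.

\begin{defn}
A \emph{$p$-adic $k$-sphere} is an $\BF_p$-sphere $X$ of formal dimension $k$ with $\widetilde H^*(X;\BZ[1/p])=0$. Its reduced integral cohomology is then $\BZ/p^\infty$, concentrated in degree $k+1$.
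\end{defn}

\begin{lem}\label{lem:cone}
The complement of a point in an $\BF_p$-sphere, and the open cone on an $\BF_p$-sphere, are acyclic orientable $\BF_p$-manifolds. Conversely, if $X$ is an acyclic orientable $\BF_p$-manifold of formal dimension at least $2$, then $X^+$ is an $\BF_p$-sphere.
\end{lem}
\begin{proof}
The first statement follows from duality, and from the fact that the local cohomology at a cone point is the shifted reduced cohomology of the base. For the converse, duality gives the cohomology of $X^+$. By cohomological local connectedness, the system $\widetilde H^*(L)$, with $L\subset X$ compact, satisfies the Mittag-Leffler condition. Its limit is $\widetilde H^*(X)=0$, so it is pro-zero. The exact sequences of the pairs $(X^+,L)$ now give the local cohomology at infinity.
\end{proof}

\subsection{Telescopes and controlled algebra}

Let $\Theta$ be a point or a circle, and let $A$ be a finite-dimensional compact metric space with a map to $\Theta$. Embed $A$ over $\Theta$ in the interior of $N_1=\Theta\times D^d$, where $D^d$ is a convex polytope. Choose compact polyhedral neighbourhoods $N_1\supset N_2\supset\cdots$ of $A$ with intersection $A$. Following Milnor \cite{Milnor}, form the \emph{telescope}
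\[
T=\bigcup_{i\ge1}N_i\times\Big[\frac1{i+1},\frac1i\Big],\qquad \widehat T=T\cup(A\times\{0\}).
\]
The space $\widehat T$ is compact. The homotopy $(x,t)\mapsto(x,\max(t,\tau))$ shows three things:
\begin{itemize}
\item $T$ and $\widehat T$ have the homotopy type of $\Theta$;
\item each neighbourhood $O$ of a point of $A$ contains a neighbourhood $O'$ such that $O'\cap T$ contracts in $O\cap T$;
\item the local cohomology of $\widehat T$ at each point of $A$ is pro-zero.
\end{itemize}

Let $V$ be a space with a proper map to $T$, and write $V_O$ for the preimage of $O\subset\widehat T$. We give $V\cup A$ the topology generated by the open subsets of $V$ and the preimages of open subsets of $\widehat T$; it is compact. A family of compact sets in $V$ is \emph{null} if it is locally finite and the diameters of its images in $T$ tend to zero. We call $V$ \emph{locally $r$-connected at $x\in A$} if each neighbourhood $O$ of $x$ contains a neighbourhood $O'$ such that $V_{O'}\ne\emptyset$ and spheres of dimension at most $r$ in $V_{O'}$ contract in $V_O$. The Hurewicz theorem holds for the inverse system $(V_O)$, with the usual proof.

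Let a finite group $\Gamma$ act on $\widehat T$ by isometries, preserving $A$. We use the following two additive categories, with the involution given by transposition.

\begin{defn}
An object of $\CC^\Gamma(A;R)$ is a free $R$-module with a basis permuted freely by $\Gamma$, together with an equivariant map from the basis to $T$ which is finite over compact sets. A morphism is an equivariant linear map such that, for every $\delta>0$, only finitely many nonzero matrix entries join points at distance more than $\delta$.

Given a fixed point $\infty\in A$, the \emph{germ category} $\CG^\Gamma(A;R)$ is obtained by identifying morphisms which agree on all basis elements in some neighbourhood of $A\setminus\{\infty\}$. We omit $\Gamma$ when it is trivial.
\end{defn}

If a polyhedron $V$ with a free $\Gamma$-action maps properly and equivariantly to $T$, then a triangulation by a null family of simplices gives a chain complex $C(V)$ in these categories. Its dual computes cohomology with compact supports. A complex is \emph{locally acyclic at $x$} in degree $i$ if each neighbourhood $O$ of $x$ contains a neighbourhood $O'$ such that $i$-cycles supported in $O'$ bound chains supported in $O$. It is \emph{contractible through degree $r$} if there are morphisms $s$ with $\partial s+s\partial=1$ in degrees at most $r$.

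\begin{lem}\label{lem:criterion}
Let $C$ be a bounded complex. If, in degrees at most $r$, it is acyclic and locally acyclic at every point of $A$, then it is contractible through degree $r$ in $\CC^\Gamma$. For the same conclusion in $\CG^\Gamma$, local acyclicity at the points of $A\setminus\{\infty\}$ suffices.
\end{lem}
\begin{proof}
We construct $s$ by induction on the degree. Take one basis element $e$ from each orbit. Choose a chain $s(e)$ bounding the cycle $e-s\partial e$, and supported in a ball about $e$ of nearly minimal radius. If these radii did not tend to zero, a subsequence of the elements $e$ would converge to a point of $A$ at which local acyclicity fails. In the germ category, put $s(e)=0$ whenever there is no such chain of radius less than $d(e,\infty)$. By the same argument, this does not happen near any point of $A\setminus\{\infty\}$.
\end{proof}

Conversely, a contraction implies local acyclicity, and it can be transposed. So if the mapping cone of $C(V)\to C(T)$ is contractible through degree $r$, then the maps $H^i_c(T_O)\to H^i_c(V_O)$ form a pro-isomorphism for $i<r$. If the contraction is in $\CC$, then also $H^i_c(T)\cong H^i_c(V)$ for $i<r$.

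The category $\CC(A;R)$ is equivalent to the continuously controlled category of the cone on $A$: move each basis element to a nearest point of $A\times(0,1]$. Its $K$- and $L$-theory are known.

\begin{thm}[Carlsson--Pedersen \cite{CP}]\label{thm:CP}
Let $E$ be non-connective $K$-theory or $L^{-\infty}$-theory, and let $R$ be a ring with involution such that $K_b(R)=0$ for $b\ll0$. Then $A\mapsto E_{*+1}(\CC(A;R))$ is a reduced Steenrod homology theory on compact metric spaces, with coefficients $E_*(R)$.
\end{thm}

For finite-dimensional $A$, there are consequently a natural spectral sequence \cite{KKS} and an exact sequence \cite{Milnor}:
\begin{gather}
\widetilde H^{\rm st}_a\big(A;E_b(R)\big)\Longrightarrow E_{a+b+1}\big(\CC(A;R)\big),\label{eq:ss}\\
0\to\Ext\big(\widetilde H^{a+1}(A;\BZ),J\big)\to\widetilde H^{\rm st}_a(A;J)\to\Hom\big(\widetilde H^a(A;\BZ),J\big)\to0.\label{eq:uct}
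\end{gather}
We also use the exact sequences of Karoubi filtrations from \cite{CP}. The objects whose bases accumulate only in a given closed invariant subset of $A$ form such a filtration, and this gives Mayer--Vietoris sequences for closed invariant covers. For the subset $\{\infty\}$ the subcategory has an Eilenberg swindle, so $E_*(\CC)\cong E_*(\CG)$.

Finally, suppose that $K_i$ of an additive category vanishes for all $i\le0$. Then every object of its idempotent completion is stably an object of the category, and $L^h_*=L_*^{-\infty}$ by the Rothenberg sequences \cite{Ran92}.

\subsection{Surgery}

We use algebraic surgery in additive categories \cite{Ran80,Ran92}. \emph{Surgery data} on an $n$-dimensional symmetric Poincar\'e complex $(C,\varphi)$ consist of a chain map $f\colon C\to D$ and a null-homotopy $\delta\varphi$ of the image of $\varphi$. Their \emph{effect} is a Poincar\'e complex with chain modules
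\[
C'_r=C_r\oplus D_{r+1}\oplus D^{n-r+1},
\]
namely the total complex of $D^{n-*}\to C\to D$. It is contractible exactly when the data form a null-cobordism. The trace of a geometric surgery provides such data, whose effect is the chain complex of the new manifold. Below, \emph{framed} means stably framed.

The next lemma is the standard surgery below the middle dimension; compare \cite{FP}.

\begin{lem}\label{lem:below}
Let $V$ be a smooth free $\Gamma$-manifold of dimension $n\ge6$, with framed quotient and a proper equivariant map to $T$. Put $\nu=\lfloor n/2\rfloor$. Equivariant framed surgeries on null families of spheres of dimension less than $\nu$ make the map $V\to T$ $\nu$-connected, and make $V$ locally $(\nu-1)$-connected at every point of $A$.
\end{lem}
\begin{proof}
Lift the map to $T\times E\Gamma$, where $E\Gamma$ has finite skeleta. After adding a null family of $n$-spheres, $V$ is non-empty near every point of $A$. Suppose that the map is $i$-connected and that $V$ is locally $(i-1)$-connected at $A$, where $i<\nu$. Deform the cells of dimension at most $i$ of the mapping cylinder into $V$, one orbit at a time. If the homotopies are chosen as in Lemma~\ref{lem:criterion}, they form a null family.

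The boundaries of the $(i+1)$-cells now form a null family of $i$-spheres in $V$, with null-homotopies in $T\times E\Gamma$. Attaching cells along them raises both connectivities by one. Since $2i+2\le n$, the spheres can be embedded disjointly in $V/\Gamma$ with normal framings compatible with the given framing, and surgery has the same effect in this range as attaching cells.
\end{proof}

\begin{lem}\label{lem:telescope}
Let $A$ be either a $p$-adic $(n-1)$-sphere, with $\Theta$ a point, or the mapping torus of a degree one homeomorphism of a $p$-adic $(n-2)$-sphere, with $\Theta=S^1$. Then the locally finite homology group $H^{\rm lf}_n(T;\BZ)$ is $\Zp$. Each generator $z$ of it is the class of a framed $n$-manifold mapped properly to $T$, and makes $C(T;\BF_p)$ an $n$-dimensional Poincar\'e complex in $\CC(A;\BF_p)$.
\end{lem}
\begin{proof}
The group $H^i_c(T;\BZ)=H^i(\widehat T,A;\BZ)$ is $\BZ/p^\infty$ for $i=n+1$, and in the second case also for $i=n$. It is zero otherwise. Hence
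\[
H^{\rm lf}_n(T;\BZ)=\Ext(\BZ/p^\infty,\BZ)=\Zp,
\]
and evaluation identifies this group with $\Hom(H^n_c(T;\BZ/p^\infty),\BZ/p^\infty)$. With finitely generated coefficients, $H^{\rm lf}_a(T)$ vanishes unless $a=n-1$ or $n$. So the Atiyah--Hirzebruch spectral sequence for proper framed bordism has no differentials, and $z$ is represented.

The class $z$ is nonzero on $H_c^n(T)=\BF_p$. In the second case, multiplication by a generator of $H^1(S^1)$ maps $H_c^{n-1}(T)$ isomorphically to $H^n_c(T)$. Thus the cap product with $z$ is an isomorphism $H_c^{n-*}(T)\to H_*(T)$.

At a point of $A$, the system $H^*_c(T_O)$ is pro-isomorphic to $H_c^{*-1}(O\cap A)$. As $A$ is a connected orientable $\BF_p$-manifold, this is a copy of $\BF_p$ in degree $n$, mapping onto $H^n_c(T)$. The system $H_*(T_O)$ is pro-isomorphic to the homology of a point. So the mapping cone of the cap product is locally acyclic, and Lemma~\ref{lem:criterion} applies.
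\end{proof}

\section{\texorpdfstring{A $p$-adic sphere}{A p-adic sphere}}\label{sec:sphere}

The aim of this section is the following.

\begin{prop}\label{prop:B}
There is a $p$-adic $6$-sphere $B$ with $\dim B\le7$.
\end{prop}

Write $S=S^6$. Let $q\colon K'\to K$ be a map to a metric space. A map $g\colon S\to K'$ is \emph{$UV^1(\delta)$ over $K$} if it has the following property. Given a map $\alpha$ from a compact polyhedron of dimension at most $2$ to $K'$, any lift of $\alpha$ over a subpolyhedron extends to a map $\bar\alpha$ into $S$ such that $g\bar\alpha$ is homotopic to $\alpha$, relative to the subpolyhedron, with tracks of diameter less than $\delta$ in $K$.

The map is \emph{$UV^1$} if this holds for $q=\mathrm{id}$ and all $\delta>0$. A $UV^1$ map is onto, and the preimage of a contractible open set is simply connected. We need a special case of the controlled Bestvina--Walsh theorem.

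\begin{thm}[Bryant--Ferry--Mio \cite{BFM}; cf.\ {\cite[Section~4]{BFMW}}]\label{thm:UV}
There is a constant $c$ with the following property. If $K'$ is a compact connected polyhedron and $g\colon S\to K'$ is $UV^1(\delta)$ over $K$, then $g$ is homotopic to a $UV^1$ map, with tracks of diameter less than $c\delta$ in $K$.
\end{thm}

Call $f\colon S\to K$ \emph{admissible} if it is $UV^1$ and $K$ is a compact $\BZ[1/p]$-acyclic polyhedron of dimension at most $7$. We write $\bar B(y,\eta)$ for a closed ball.

\begin{lem}\label{lem:step}
Let $f\colon S\to K$ be admissible and $\epsilon>0$. There are an admissible map $f'\colon S\to K'$, a $1$-Lipschitz map $q\colon K'\to K$ with $d(qf',f)<\epsilon$, and $\eta>0$, such that for every $y\in K'$ we have
\[
f'^{-1}\bar B(y,\eta)\subset f^{-1}\bar B(q(y),4\epsilon),
\]
and this inclusion induces zero on reduced cohomology.
\end{lem}
\begin{proof}
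Take a high iterated barycentric subdivision of $K$, and a simplicial approximation $q\colon S\to K$ of $f$. We build $K'$ from $S$ by attaching finitely many cells along piecewise linear maps, extending $q$ as we go. A quantity measured in $K$ is called \emph{small} if it tends to zero, uniformly, as the subdivision is refined. Every small set lies in a small contractible subcomplex, namely a star in a coarser subdivision.

\smallskip\noindent\emph{Step 1.}
Proceed by induction over the simplices $\sigma$ of $K$. Attach cells of dimension at most $2$ to $(S\cap q^{-1}\sigma)\cup Y_{\partial\sigma}$ to obtain a non-empty simply connected complex $Y_\sigma$, and map the new cells into $\sigma$. Here $Y_L=\bigcup_{\tau\subset L}Y_\tau$ for a subcomplex $L$. Put $Y=Y_K$. By van Kampen's theorem, $Y_L$ is simply connected when $L$ is contractible.

Since $f$ is $UV^1$, there is a retraction $r\colon Y\to S$ with $d(fr,q)$ small. On the union of $S$ and the new cells of dimension at most $1$, there is a homotopy $\psi_0$ in $Y$ from the inclusion to $r$, relative to $S$ and with small tracks. Let $\psi$ be $\psi_0$ followed by the reverse of $r\psi_0$. For each new $2$-cell $e$, the discs $e$ and $r(e)$ and the cylinder $\psi(\partial e\times[0,1])$ form a sphere
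\[
a_e\colon S^2\to Y_{L_e},
\]
where $L_e$ is a small contractible subcomplex. By the choice of $\psi$, the map $ra_e$ is null-homotopic within its own image.

\smallskip\noindent\emph{Step 2.}
Again by induction over $\sigma$, we attach cells of dimensions $3$ to $7$ to $Y_\sigma\cup Z_{\partial\sigma}$ to obtain a $\BZ[1/p]$-acyclic complex $Z_\sigma$ over $\sigma$. We require each attaching map to be $p$ times a homotopy class of the part of $Z_\sigma$ already built.

To see that this is possible, use homology with coefficients in $\BZ[1/p]$. The complex $Y_\sigma\cup Z_{\partial\sigma}$ is simply connected. It is obtained from $Z_{\partial\sigma}$, which has the homology of $\partial\sigma$, by adding cells of dimension at most $6$. So its $H_7$ vanishes and its $H_6$ is free. By the Hurewicz theorem modulo finite $p$-groups, we can kill $H_2,\dots,H_5$ in turn by cells of the required kind. This keeps $H_7$ zero and $H_6$ free. Finally we attach $7$-cells along a basis of $H_6$.

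By Mayer--Vietoris, $Z_L$ has the $\BZ[1/p]$-homology of $L$. So $Z=Z_K$ is $\BZ[1/p]$-acyclic, and each $Z_{L_e}$ is simply connected and $\BZ[1/p]$-acyclic.

\smallskip\noindent\emph{Step 3.}
For each $e$, attach a $3$-cell along $a_e$. Its union with $Z_{L_e}$ has the $\BZ[1/p]$-homology of $S^3$. Kill this homology by a $4$-cell attached along $p$ times a homotopy class, and map both cells into $L_e$. Let $K'$ be the resulting polyhedron. It is $\BZ[1/p]$-acyclic, of dimension at most $7$. Metrize it so that $q$ is $1$-Lipschitz.

A map of a $2$-dimensional polyhedron into $K'$ can be pushed off the cells outside $Y$, which are small and have dimension at least $3$. The homotopy $\psi$, extended across the $3$-cells just attached, then deforms it into $S$, keeping $S$ fixed. Thus the inclusion $S\to K'$ is $UV^1(\delta)$ over $K$ with $\delta$ small. By Theorem~\ref{thm:UV} it is homotopic to an admissible map $f'$, with small tracks. We take the subdivision so fine that all the small quantities above are less than $\epsilon/3$. In particular $d(qf',f)<\epsilon$.

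\smallskip\noindent\emph{Step 4.}
Choose $\eta$ so that each ball $\bar B(y,\eta)$ lies in a contractible open set $O$ with $q(O)\subset\bar B(q(y),\epsilon)$. Put $N=f^{-1}\bar B(q(y),4\epsilon)$. Then $f'^{-1}O\subset N$, and $f'^{-1}O$ is simply connected. It remains to show that a class $u\in H^i(N)$, $i\ge2$, vanishes on $f'^{-1}O$.

Let $L$ be the union of the simplices meeting $\bar B(q(y),3\epsilon)$. Then $r(Y_L)\subset N$, so $r^*u$ is defined on $Y_L$. A mod $p$ class extends over any cell attached along a $p$-th multiple. Our class also extends over the $3$-cell attached along $a_e$ when $L_e\subset L$, because $ra_e$ is null-homotopic in $N$. So $r^*u$ extends to a class $\tilde u$ on a subcomplex containing $q^{-1}\bar B(q(y),2\epsilon)$. This subcomplex contains the tracks of the points of $f'^{-1}O$ under the homotopy from the inclusion to $f'$. Hence the restriction of $u$ to $f'^{-1}O$ is $f'^*(\tilde u|_O)=0$.
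\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:B}]
Start from the constant map $f_0$, and apply Lemma~\ref{lem:step} to $f_i\colon S\to K_i$ and $\epsilon_i$ to obtain $f_{i+1}$, $q_i$ and $\eta_i$. Choose $\epsilon_{i+1}\le\min(\epsilon_i/2,\eta_i/4)$. The space $B=\varprojlim K_i$ is $\BZ[1/p]$-acyclic and has dimension at most $7$. The projections of the maps $f_j$ to $K_i$ converge to a map within $2\epsilon_i$ of $f_i$, and these limits define $f\colon S\to B$.

The fibre of $f$ over $b=(b_i)$ is the intersection of the nested non-empty compact sets $f_i^{-1}\bar B(b_i,4\epsilon_i)$. By Lemma~\ref{lem:step} it is acyclic. The Vietoris--Begle theorem gives $H^*(B)\cong H^*(S)$, and
\[
H^*_c(O)\cong H^*_c(f^{-1}O)\cong H_{6-*}(f^{-1}O)
\]
for open $O\subset B$. As $O$ shrinks to $b$, the sets $f^{-1}O$ shrink to an acyclic compact set. So the last system is pro-isomorphic to $\BF_p$, placed in degree $*=6$.
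\end{proof}

We fix $B$, and write $B^\circ$ for the complement of a point in it. This is an acyclic orientable $\BF_p$-manifold with $H^*_c(B^\circ;\BZ[1/p])=0$. Consequently
\begin{equation}\label{eq:product}
H^*_c(X\times B^\circ;\BZ[1/p])=0\quad\text{for every locally compact }X.
\end{equation}

\section{Exotic orientation characters}\label{sec:exotic}

In this section we prove Theorem~\ref{thm:exotic}. We first fill in the spaces of Lemma~\ref{lem:telescope} by smooth manifolds.

\begin{prop}\label{prop:filling}
Let $A$, $T$ and $z$ be as in Lemma~\ref{lem:telescope}, with $n=7$ or $15$. There is an oriented smooth $n$-manifold $W$ with a proper map to $T$ which represents $z$, induces an isomorphism of fundamental groups, and induces a chain equivalence in $\CC(A;\BF_p)$.
\end{prop}
\begin{proof}
Write $n=2s+1$ and $\CC=\CC(A;\BF_p)$. Since $\BF_p$ has no negative $K$-groups, \eqref{eq:ss} gives $K_i(\CC)=0$ for $i\le0$. The groups $L_b(\BF_p)$ are finite $2$-groups, and vanish for odd $b$. The map $A\to\Theta$ is an isomorphism on $\BZ[1/p]$-cohomology, so by \eqref{eq:ss} and \eqref{eq:uct} it induces an isomorphism on $L$-groups. Thus $L_n(\CC)$ is $0$ if $\Theta$ is a point, and is $L_{n-2}(\BF_p)=0$ if $\Theta=S^1$.

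By Lemmas~\ref{lem:telescope} and \ref{lem:below}, $z$ is represented by an $s$-connected map $W\to T$, where $W$ is framed and locally $(s-1)$-connected at $A$. This map has degree one, so there is a splitting of symmetric Poincar\'e complexes in $\CC$
\[
C(W)\simeq C(T)\oplus\CK.
\]
The kernel $\CK$ is contractible through degree $s-1$. As $p$ is odd, symmetric and quadratic structures agree. Hence $\CK$ has a null-cobordism $(\CK\to D,\delta\varphi)$.

By algebraic surgery below the middle dimension in the interior of this null-cobordism, we may assume that $D$ is contractible through degree $s$. Then so is the mapping cone of $\CK\to D$, which is equivalent to $D^{2s+2-*}$. Therefore $D$ is equivalent to a single object $Q^*$ of the idempotent completion, in degree $s+1$. After adding a hyperbolic form to $D$, we may take $Q$ in $\CC$.

We now have surgery data $(f\colon C(W)\to D,\delta\varphi)$ whose effect is equivalent to $C(T)$. We realize them geometrically, as in odd-dimensional homology surgery \cite{CS}.

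The dual of $f$ sends the basis of $Q$ to a null family of mod $p$ $s$-cycles of $W$. By the Hurewicz theorem, used locally at $A$ for all but finitely many of them, they are represented by a null family of $s$-spheres. By general position these are disjointly embedded, and their normal bundles are trivial because $W$ is framed. A choice of normal framings gives surgery data $(f,\delta\varphi')$ with the same chain map $f$, up to homotopy.

Two null-homotopies belonging to the same $f$ differ, up to homotopy, by a symmetric form on $Q$; here we use that $s$ is odd. Suppose that both come from framed links which are joined by a regular homotopy. Then this form is the intersection form of the immersed $(s+1)$-spheres made of the track of the homotopy and the core discs of the two traces. It equals $b+b^{\top}$, where the matrix $b$ counts the double points of the track.

Since $p$ is odd, $\delta\varphi-\delta\varphi'$ can be written as $b+b^\top$ with $b$ a morphism of $\CC$. Lift the entries of $b$ to integers, keeping zero entries zero. The corresponding crossings can be realized by finger moves along a null family of arcs, because $W$ is connected and locally $0$-connected at $A$. The new link has surgery data $(f,\delta\varphi)$.

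Perform surgery on this link. The class $z$ and the fundamental group are unchanged, and the chain complex of the new manifold $W$ is equivalent to $C(T)$. So $W$ has the mod $p$ homology of $\Theta$, and $H_*(W_O)$ is pro-isomorphic to the homology of a point at each point of $A$. The map $W\to T$ is therefore an equivalence in $\CC$, by Lemma~\ref{lem:criterion}.
\end{proof}

Write $\widehat W_z=W\cup A$. Compare it with $\widehat T$ by the five lemma. We find that $\widehat W_z$ has the cohomology of $\Theta$, and that its local cohomology is pro-zero at the points of $A$.

Embed $\Theta$ in $W$, as a point or as a circle generating $\pi_1(W)$, and let $N$ be an open tubular neighbourhood. Put $\Omega_z=\widehat W_z\setminus N$. The maps $H^*_c(N)\to H^*_c(W)$ and $H^*(\widehat W_z)\to H^*(\overline N)$ are isomorphisms. Hence the restrictions
\begin{equation}\label{eq:cobordism}
H^*(A)\longleftarrow H^*(\Omega_z)\longrightarrow H^*(\partial N)
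\end{equation}
are isomorphisms, with coefficients in $\BF_p$ and therefore also in $\BZ/p^\infty$.

\begin{lem}\label{lem:gluing}
Let $X'$ be either a second space $\widehat W_{z'}$ with the same $A$, or the mapping cylinder of $A\to\Theta$. Then $X=\widehat W_z\cup_AX'$ is an orientable $\BF_p$-manifold of formal dimension $n$.
\end{lem}
\begin{proof}
The complement of $A$ is an $\BF_p$-manifold, by Lemma~\ref{lem:cone} in the second case. In both cases the local cohomology of $X'$ is pro-zero at the points of $A$. So that of $X$ is pro-isomorphic to $H^*_c(W_O)\cong H_{n-*}(W_O)$, as required. The space $X$ is connected, and $H^n_c(W)$ injects into $H^n(X)$ because $H^{n-1}(X')=0$. So $X$ is orientable.
\end{proof}

\begin{prop}\label{prop:degree}
For every $\omega\in\Zp^\times$ there is a $p$-adic $13$-sphere $F_0$, with $\dim F_0\le14$, which has a homeomorphism $h$ of degree $\omega$.
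\end{prop}
\begin{proof}
Take $A=B$, and form the block $\Omega_z\cup_B\Omega_{\omega z}$. It has two smooth boundary spheres. Identify both with $S^6$, orienting each as the boundary of the ball that was removed. For $u\in H^6(\Omega_z;\BZ/p^\infty)$, the value of $u$ on the boundary sphere is, up to a universal sign, the value on $z$ of the coboundary of $u|_B$. So a class on the block which has value $a$ on the first sphere has value $\omega a$ on the second.

Glue copies of the block, indexed by $\BZ$, into a chain, attaching the second sphere of each copy to the first sphere of the next by the identity. By Lemma~\ref{lem:gluing} the chain is an $\BF_p$-manifold of formal dimension $7$. Let $X$ be its compactification by two points $\pm\infty$.

Each gluing sphere cuts $X$ into two closed halves, and these are acyclic by \eqref{eq:cobordism}. Therefore $X$ has the cohomology of $S^7$. Also, the points $\pm\infty$ have arbitrarily small neighbourhoods with acyclic complements, so $X$ is an $\BF_p$-sphere. The Mayer--Vietoris sequence identifies $H^7(X;\BZ/p^\infty)$ with the sixth cohomology of the chain. Hence the shift by one block, or its inverse, has degree $\omega$.

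Put $F_0=\big((X\setminus\{-\infty\})\times B^\circ\big)^+$, and let $h$ act on the first factor. Then $h$ has degree $\omega$, and $F_0$ is a $p$-adic $13$-sphere by Lemma~\ref{lem:cone} and \eqref{eq:product}. The sum theorem for dimension gives $\dim X\le7$, so $\dim F_0\le14$.
\end{proof}

It remains to replace $h$ by a homeomorphism of finite order. Let $c$ generate $H$, and let $\omega\in\Zp$ be the $m$-th root of unity which reduces to $w(c)$. Take $F_0$ and $h$ as above. Let $D$ be the open cone on $F_0$, and $Q$ the mapping torus of $h^m$ acting on $D$.

\begin{lem}\label{lem:Sigma}
The space $Q$ is an open subset of an acyclic orientable $\BF_p$-manifold $\Sigma$ of formal dimension $15$, with $\dim\Sigma\le16$.
\end{lem}
\begin{proof}
The degree of $h^m$ is exactly $1$. So Proposition~\ref{prop:filling} applies, with $n=15$, to the mapping torus $A$ of $h^m$ on $F_0$. The mapping cylinder of $A\to S^1$ is $Q\cup A$. Glue $\Omega_z$ to it along $A$. By \eqref{eq:cobordism}, the result has the cohomology of a circle, and this cohomology restricts isomorphically to a longitude of the smooth boundary $S^1\times S^{13}$. Attach a $2$-handle along this longitude and delete the boundary. The space $\Sigma$ so obtained is acyclic, and it is an orientable $\BF_p$-manifold by Lemma~\ref{lem:gluing}.
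\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
Let $\Delta$ be the infinite mapping telescope of degree $p$ maps of the circle. Its $1$-skeleton is a ray with loops $a_0,a_1,\dots$, and its $2$-cells are attached along the words $a_i^{-1}a_{i+1}^p$. The homomorphism $\ell\colon\pi_1(\Delta^{(1)})\to\BZ$ with $\ell(a_i)=1$ sends each of these words to $m$. So it defines a covering $\widetilde\Delta\to\Delta$ with group $H$. This covering is again a telescope of degree $p$ maps of the circle, and is therefore acyclic.

Thicken $\Delta^{(1)}$ to an orientable $4$-manifold. Represent the attaching words by a locally finite family of disjoint circles in its boundary, with disjoint neighbourhoods $S^1\times\BR^2$, and delete the rest of the boundary. Over this manifold, let $\CE$ be the flat bundle with fibre $D$ and monodromy $h^\ell$. Each component of its boundary is $Q\times\BR^2$. To each of them attach a copy of
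\[
\big(Q\times\{0\}\ \cup\ \Sigma\times(0,1)\big)\times\BR^2\ \subset\ \Sigma\times[0,1)\times\BR^2 .
\]
The result is locally homeomorphic to $D\times\BR^4$ or to $\Sigma\times\BR^3$. So it is an $\BF_p$-manifold of formal dimension $18$ and covering dimension at most $19$.

The $H$-covering $\widetilde\CE\to\CE$ defined by $\ell$ is trivial over each boundary component. Extend it trivially over the attached pieces, and let $F_1$ be the total space. Now $\widetilde\CE$ has the homotopy type of the $1$-skeleton of $\widetilde\Delta$. The attached pieces are acyclic, and they meet $\widetilde\CE$ in homotopy circles corresponding to the boundaries of the $2$-cells. So $H^*(F_1)\cong H^*(\widetilde\Delta)$, and $F_1$ is acyclic.

All monodromies of $\widetilde\CE$ are powers of $h^m$, so $\widetilde\CE$ is orientable. Its orientation extends over the attached pieces, because $\Sigma$ is orientable and $Q$ is connected. The deck transformation $c$ multiplies the orientation by $w(c)^{\pm1}$. Replacing $h$ by $h^{-1}$ if necessary, we obtain the character $w$.
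\end{proof}

\section{Realizing the fixed point set}\label{sec:fixed}

From now on $G=\Aff(\BF_p)=P\rtimes H$, where $P=\BF_p$ and $H=\BF_p^\times$. Take $F_1$ from Theorem~\ref{thm:exotic} with
\[
w(c)=c^{-78},
\]
and put $F=F_1\times B^\circ$, with $H$ acting on the first factor. By Lemma~\ref{lem:cone} and \eqref{eq:product}, $F^+$ is a $p$-adic $24$-sphere, and $\dim F^+\le26$. This section is devoted to the following result.

\begin{thm}\label{thm:U}
There is a topological $180$-manifold $U$ with an action of $G$ such that
\begin{enumerate}[\indent(a)]
\item $U^P=F$, with the given action of $H$;
\item $G$ acts freely on $V=U\setminus F$, and $V/G$ is a framed smooth manifold;
\item $V$ is locally $97$-connected at every point of $F$;
\item $H_i(U;\BZ)=0$ for $i\ge92$.
\end{enumerate}
\end{thm}

We first choose a telescope. Since $\dim F/H\le26$, there is an $H$-map $\gamma\colon F\to S^{27}\subset\BC^{14}$, where $H$ acts on $\BC^{14}$ through a faithful character. There is also an embedding $\iota\colon F^+/H\to\BR^{53}$ with $\iota(\infty)=0$. Then $x\mapsto(|\iota(x)|\gamma(x),\iota(x))$ embeds $F^+$ equivariantly in an $81$-dimensional representation. We obtain an $H$-invariant telescope $T$ for $F^+$, with $\Theta$ a point and
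\[
\dim T=82 .
\]
We let $G$ act on $\widehat T$ through $H$. Note that $H$ acts freely on a neighbourhood of $F$. We abbreviate $\CG^\Gamma(F^+;R)$ to $\CG^\Gamma(R)$.

\begin{lem}\label{lem:vanishing}
We have $K_i(\CG^G(\BZ))=0$ for $i\le0$, and $L_{180}(\CG^G(\BZ))=0$.
\end{lem}
\begin{proof}
First replace $G$ by $P$, so that the category becomes $\CG(F^+;\BZ[P])$. We have $K_b(\BZ[P])=0$ for $b\le-2$ \cite{Carter}. The groups $L_b(\BZ[P])$ are finitely generated after inverting $2$, and are killed by a power of $2$ when $b$ is odd \cite[Chapter~13A]{Wall}. The reduced integral cohomology of $F^+$ is $\BZ/p^\infty$ in degree $25$. So \eqref{eq:ss} and \eqref{eq:uct} show that $K_i=0$ for $i\le0$, and that
\[
L_{180}(\CG^P(\BZ))\cong\Ext\big(\BZ/p^\infty,L_{155}(\BZ[P])\big)=0 .
\]

Restriction to $P$ followed by induction to $G$ is the functor $\Phi=\BZ[H]\otimes-$. It now suffices to prove that $\Phi$ induces an automorphism of $E_*(\CG^G(\BZ))$, for $E=K$ and $E=L^{-\infty}$. For a closed invariant set $Z\subset F$, let $E_*(Z)$ denote the groups of the subcategory of objects whose bases accumulate only in $Z\cup\{\infty\}$. The functor $\Phi$ preserves these subcategories, so it acts on their Mayer--Vietoris sequences.

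Suppose that $Z=H\times Z_1\times B^\circ$, where $Z_1\subset F_1$ is closed and disjoint from its other translates. The subcategory is then equivalent to $\CG((Z_1\times B^\circ)^+;\BZ[P])$, and $\Phi$ becomes the sum of $m$ copies of the identity functor. By \eqref{eq:product}, the reduced integral cohomology of $(Z_1\times B^\circ)^+$ is $p$-primary torsion. By \eqref{eq:ss} and \eqref{eq:uct}, multiplication by $m$ is therefore invertible on $E_*(Z)$.

The space $F$ is a finite union of sets of this form: pull back a finite cover of a lens space by small closed sets along a classifying map of $F_1\to F_1/H$. Their intersections have the same form. Induction and the five lemma complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:U}]
\emph{Step 1: a first approximation to $V$.}
By Lemma~\ref{lem:telescope}, a generator $z$ of $H^{\rm lf}_{25}(T;\BZ)$ is represented by a framed $25$-manifold $N\to T$. Modulo $p$ we have $c_*z=c^{-78}z$ for $c\in H$.

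The positive stable stems have no $p$-torsion below degree $2p-3$, and $p>100$. So a generator of $H_{155}(BP;\BZ)$ is represented by a closed framed manifold $\Lambda\to BP$. Let $\widetilde\Lambda$ be its $P$-covering, and put
\[
V_0=G\times_P(N\times\widetilde\Lambda).
\]
This is a free $G$-manifold of dimension $180$, with framed quotient and a proper equivariant map to $T$.

Let $P$ act freely and linearly on $S^{155}$. As a $P$-manifold, $V_0$ is a disjoint union of pieces $N\times\widetilde\Lambda$ indexed by $c\in H$, with the action on the piece $c$ twisted by $c^{-1}$. Each piece has a $P$-map to $S^{155}$ which factors through $\widetilde\Lambda$. Multiplication by $c$ acts on $H_{155}(BP)=H_{155}(S^{155}/P)$ as $c^{78}$. Hence the class of $V_0/P$ in $H^{\rm lf}_{180}(T\times S^{155}/P)$ is
\begin{equation}\label{eq:class}
\sum_{c\in H}\big(c^{-78}z\big)\times\big(c^{78}[\Lambda]\big)=m\,z\times[\Lambda]\neq0 .
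\end{equation}
This is the only place where the orientation character is used.

Apply Lemma~\ref{lem:below}. We obtain an $89$-connected free $G$-manifold $V$ which is locally $89$-connected at $F^+$. The handles involved have index at most $90$, so the $P$-map to $S^{155}$ extends over the trace of the surgeries. Thus $V/P$ also represents the class \eqref{eq:class}.

\smallskip\noindent\emph{Step 2: the kernel.}
Let $C=C(V;\BZ)$. By a \emph{middle summand} of a complex $C$ we mean an object $M$ of the idempotent completion, placed in degree $90$, with chain maps $i\colon M\to C$ and $\pi\colon C\to M$, such that $\pi i=1$ and $1-i\pi$ has the form $\partial s+s\partial$ on $C_{90}$. Such an object represents the functor $X\mapsto H_{90}(\Hom(X,C))$. It is therefore unique and functorial in $C$. It remains a middle summand after reducing mod $p$ or forgetting a group action.

We find one in $\CG^H(\BZ)$. As $H$ acts freely near $F$, the complex $D=C(T;\BZ)$ lies in this category. It vanishes above degree $82$. So the $180$-dimensional symmetric structure of $C$ maps to zero in $D$, and we can do algebraic surgery on $C\to D$. The effect $C'$ agrees with $C$ in degrees $89$, $90$ and $91$, duality map included.

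The complex $C'$ is contractible through degree $89$. Indeed, the mapping cone of $C\to D$ is contractible through degree $90$ by Lemma~\ref{lem:criterion}, and $D^{180-*}$ vanishes below degree $98$. By duality $C'$ is equivalent to a single object $M$ in degree $90$. This is a middle summand of $C$, and the intersection form of $V$ is nonsingular on it.

By functoriality $G$ acts on $M$, extending the action of $H$ and preserving the form. An element $u\in P$ acts as the morphism $\pi ui$.

\smallskip\noindent\emph{Step 3: $M$ is a summand of an object of $\CG^G(\BZ)$.}
By Lemma~\ref{lem:telescope}, the class \eqref{eq:class} makes $D'=C(T\times S^{155};\BF_p)$ a Poincar\'e complex in $\CG^P(\BF_p)$. The map $C/p\to D'$ has degree one, so $C/p\simeq D'\oplus\CK$ with $\CK$ a Poincar\'e complex. The kernel $\CK$ is contractible through degree $89$ by Lemma~\ref{lem:criterion}. By duality it is equivalent to a summand $M'$ of an object of $\CG^P(\BF_p)$, placed in degree $90$.

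When $P$ is forgotten, $D'$ is equivalent to a complex which vanishes in degrees $83$ to $154$. So $M'$ is a middle summand of $C/p$. By uniqueness, $M'\cong M/p$, and this isomorphism commutes with $P$.

For a non-equivariant endomorphism $\theta$, write $\mathrm N\theta=\sum_{u\in P}u\theta u^{-1}$. The identity of a free $P$-object is of this form, and hence so is the identity of $M/p$. Lifting matrix entries to $\BZ$, we find endomorphisms $\theta'$ and $\theta''$ of $M$ with $1=\mathrm N\theta'+p\theta''$. Here $\theta''$ commutes with $P$, so $\theta_0=\theta'+\theta''$ satisfies $\mathrm N\theta_0=1$. The endomorphism
\[
\theta=1-\sum_{c\in H}c\theta_0c^{-1}
\]
commutes with $H$, and $\mathrm N\theta=p-m=1$. Consider the object $\BZ[P]\otimes C_{90}$ of $\CG^G(\BZ)$ induced from $H$. The maps
\[
y\mapsto\sum_{u\in P}u\otimes i\theta u^{-1}y,\qquad u\otimes x\mapsto u\pi x
\]
are $G$-equivariant, and exhibit $M$ as a retract of it.

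\smallskip\noindent\emph{Step 4: surgery in the middle dimension.}
All statements in this step concern germs at $F$. A locally finite family of spheres or discs whose diameters tend to zero at the points of $F$ becomes null if we discard the members whose diameter exceeds their distance from $\infty$. This discards nothing near $F$. We perform surgery only on spheres for which all the required discs remain.

An equivariant connected sum with a null family of copies of $S^{90}\times S^{90}$ adds a hyperbolic form to $M$, and any hyperbolic form of $\CG^G(\BZ)$ arises in this way. By Step~3 and Lemma~\ref{lem:vanishing}, we may thus assume that $M$ is an object of $\CG^G(\BZ)$.

By the local Hurewicz theorem and \cite[Theorem~1.1]{Wall}, its basis is represented by an invariant null family of framed immersed spheres. Their self-intersections in $V/G$ give a quadratic refinement of the intersection form. This refinement is determined by the form, because $90$ is even and $V/G$ is orientable \cite[Theorem~5.2]{Wall}. As $L_{180}(\CG^G(\BZ))=0$, the form becomes hyperbolic after further connected sums.

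The spheres representing a basis of a Lagrangian then have zero intersection and self-intersection numbers in $\BZ[G]$. The Whitney circles lift to a null family of circles in $V$, which bound a null family of discs since $V$ is locally $1$-connected at $F$. So the spheres can be embedded disjointly in $V/G$. Perform framed surgery on them, and call the resulting $G$-manifold $V$ again.

General position shows that $V$ is still locally $88$-connected at $F$. The spheres of the dual Lagrangian show that the meridians bound locally, and the new middle summand is zero. Hence $V$ is locally $90$-connected at every point of $F$.

\smallskip\noindent\emph{Step 5: recognition.}
Put $U=V\cup F$. It is locally compact, separable, metrizable and finite-dimensional. It maps properly to $\widehat T\setminus\{\infty\}$, and it satisfies (a) and (b). Let $O$ shrink to a point of $F$. By Step~4 and Lemma~\ref{lem:criterion}, the maps
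\begin{equation}\label{eq:pro}
H^i_c(T_O;\BZ)\to H^i_c(V_O;\BZ),\qquad i\le90,
\end{equation}
form pro-isomorphisms. In degrees at most $90$, the local cohomology of $U$ is therefore that of $\widehat T$, which is pro-zero. In degrees $i>90$ it equals $H^i_c(V_O;\BZ)\cong H_{180-i}(V_O;\BZ)$, because $\dim F\le26$. This system is pro-isomorphic to $\BZ$ for $i=180$ and is pro-zero otherwise. So $U$ is a $\BZ$-manifold of formal dimension $180$.

For $90<i\le97$, the system $H_i(V_O;\BZ)\cong H_c^{180-i}(V_O;\BZ)$ is pro-zero, by \eqref{eq:pro} and $\dim T=82$. The local Hurewicz theorem gives (c).

By (c), maps of polyhedra of dimension at most $97$ into $U$ can be moved into $V$ by arbitrarily small homotopies. So $U$ is locally simply connected and has the disjoint discs property. It is also cohomologically locally connected over $\BZ$. By the Hurewicz--Newman theorem \cite{Newman}, a locally compact space with these two local connectivity properties is locally $r$-connected for all $r$. Being finite-dimensional, $U$ is an ANR.

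Thus $U$ is an ANR homology manifold, each component of which contains a Euclidean open set. By Quinn's theorem \cite{Quinn} it is a cell-like image of a manifold. As it has the disjoint discs property, it is a manifold by Edwards' theorem \cite{Daverman}.

Finally, before Step~4 the map $H^i_c(T;\BZ)\to H^i_c(V;\BZ)$ was an isomorphism for $i\le89$. Seen from either end, the trace of the surgeries in Step~4 has only handles of index $90$ and $91$. So the map remains an isomorphism for $i\le88$. In this range $H^i_c(U;\BZ)\cong H^i_c(\widehat T\setminus\{\infty\};\BZ)=0$, and Poincar\'e duality gives (d).
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Fix a faithful character $\chi$ of $H$. Let $G$ act on $\BC^{90}$ through $H$, by the scalars $\chi(c)$. Theorem~\ref{thm:main}(a) is contained in the following statement.

\begin{prop}\label{prop:euclid}
There is an action of $G$ on $\BR^{549}$ which has an invariant open subset isomorphic to $G\times_H(\BC^{90}\times\BR^{369})$. The fixed point set of $P$ is $F\times\BC^{90}\times\BR^{189}$, and its complement has an invariant smooth structure.
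\end{prop}
\begin{proof}
Start from the $360$-dimensional $G$-manifold
\[
Y_0=(U\times\BC^{90})\ \sqcup\ G\times_H(\BC^{90}\times\BR^{180}).
\]
Here $P$ fixes exactly $F\times\BC^{90}$, and each nontrivial subgroup of $H$ fixes exactly one copy of $\BR^{180}$. Every element of $G\setminus P$ is conjugate into $H$. So $Y=Y_0$ has the following three properties.
\begin{enumerate}[\indent(i)]
\item For each subgroup of prime order $q$, the fixed point set is $\BF_q$-acyclic.
\item Maps of spheres of dimension at most $97$ into $Y$ can be moved into the free part $Y^{\rm free}$.
\item $Y^{\rm free}$ is smooth, and its tangent bundle is equivariantly stably isomorphic to $Y^{\rm free}\times\BC^{90}$.
\end{enumerate}

Given such a manifold $Y$ and countably many maps $S^r\to Y$ with $r\le92$, we attach free orbits of cells along them as follows. In the boundary of $Y\times\BR\times(-\infty,0]$, embed the $i$-th sphere in $Y^{\rm free}\times\{i\}\times\{0\}$, disjointly from its translates. These spheres form a locally finite family, and (iii) provides normal framings. Attach the corresponding orbits of handles and take the interior. The new manifold contains $Y\times\BR^2$ as an open subset, and $G$ acts freely outside it. So (i)--(iii) still hold.

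Apply this for $r=0,\dots,91$, to obtain a $91$-connected manifold $Y$. By Theorem~\ref{thm:U}(d), its only reduced integral homology group is $J=H_{92}(Y;\BZ)$. This group embeds in $H_{92}(Y,Y_0;\BZ)$, so it is free abelian.

Let $Q$ be a Sylow $q$-subgroup of $G$. It is cyclic, so its singular set is the fixed point set of its subgroup of order $q$. By (i) and the localization theorem, $H^i(Q;\BF_q)\to H^i_Q(Y;\BF_q)$ is an isomorphism for large $i$. The Borel spectral sequence has only two rows, so $H^i(Q;\Hom(J,\BF_q))=0$ for large $i$. Dually, $H_i(Q;J/qJ)=0$ for large $i$. Since this holds for every $q$, the module $J$ is projective over $\BZ[G]$ \cite[Section~VI.8]{Brown}.

Attach countably many orbits of $92$-cells trivially. By the Eilenberg swindle, $J$ becomes free. Attach orbits of $93$-cells along a basis. We have used the construction $94$ times, and the result is a contractible manifold of dimension $548$. Its product with $\BR$ is contractible and simply connected at infinity, so it is homeomorphic to $\BR^{549}$ \cite{Sieb}. The remaining assertions hold by construction.
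\end{proof}

For the simple groups we need one more ingredient. Here $D_k$ is the dihedral group of order $k$, and $C_k$ is the cyclic group of order $k$.

\begin{thm}[Oliver--Segev {\cite[Section~3]{OS}}]\label{thm:OS}
Let $p\ge5$ and $p\equiv\pm3\pmod8$. Then $\PSL(2,p)$ acts on a finite $\BZ$-acyclic $2$-complex with the following orbits of cells:
\begin{itemize}
\item four orbits of vertices, with stabilizers $\BF_p\rtimes C_{(p-1)/2}$, $D_{p-1}$, $D_{p+1}$ and $A_4$;
\item four orbits of edges, with stabilizers $C_{(p-1)/2}$, $C_2^2$, $C_3$ and $C_2$, the first of which joins the first two orbits of vertices;
\item one free orbit of $2$-cells.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $H_0\le H$ be the subgroup of index two, so that the first vertex group is $G_0=P\rtimes H_0\le G$. Embed the other three vertex groups in $\SO(3)$. Choose the embedding of $D_{p-1}$ so that the edge group $H_0$ rotates a plane through the character $\chi$.

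Let $\rho$ be the $20$-dimensional representation of $\SO(3)$ on polynomials of degree at most $3$. The polynomials
\[
z,\qquad x^2+2y^2,\qquad z+\operatorname{Re}(x+iy)^3,\qquad z+x^2+2y^2
\]
have stabilizers $\SO(2)$, $C_2^2$, $C_3$ and $C_2$. Put $\rho_1=\rho^{\oplus90}\oplus\BR^{369}$, of dimension $2169$. To each of the three vertex groups in $\SO(3)$ assign the sphere $\rho_1^+$.

As a representation of $H_0$, we have $\rho_1=\BC^{90}\oplus\BR^{369}\oplus\rho_2$ for some $\rho_2$. To $G_0$ assign the sphere $(\BR^{549}\times\rho_2)^+$, where $G_0$ acts on the first factor by Proposition~\ref{prop:euclid} and on the second through $H_0$. This sphere contains $G_0\times_{H_0}\rho_1$ as an open subset. All four vertex groups preserve the orientations of their spheres.

Consider an edge with stabilizer $E$. In the sphere at each of its ends there is a point whose stabilizer is exactly $E$, and near which $E$ acts linearly as $\rho_1|_E$. For the subgroups of $\SO(3)$ this follows from the list of stabilizers above. For $G_0$ it follows in the same way, because $E$ is conjugate in $G_0$ to a subgroup of $H_0$. Using the trivial summand of $\rho_1$, we can choose the points for different edges in different orbits.

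The two representations of $E$ at the ends of an edge are isomorphic. For $E=H_0$ this holds by our choice of embedding. For $C_2^2$, $C_3$ and $C_2$ it holds because any two embeddings in $\SO(3)$ are conjugate.

We can therefore thicken the $1$-skeleton equivariantly. Replace each vertex by the cone on its sphere, which is a $2170$-ball. Replace each edge by a $1$-handle, attached along linear discs about the chosen points. Since $\rho_1$ has a trivial summand, the handles can be attached compatibly with the orientations. We obtain a compact oriented topological manifold with an orientation preserving action of $\PSL(2,p)$, equivariantly homotopy equivalent to the $1$-skeleton.

Every loop in this manifold can be moved into the boundary. It can then be moved into the free part of the boundary, as the singular set has codimension at least two. The quotient of this free part is an orientable smooth manifold. So we can attach a free orbit of $2$-handles along the attaching curves of the $2$-cells in Theorem~\ref{thm:OS}.

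The result is a compact $\BZ$-acyclic manifold. Its boundary is an integral homology $2169$-sphere on which $\PSL(2,p)$ acts effectively. The action extends to the double suspension, which is homeomorphic to $S^{2171}$ by the theorem of Cannon and Edwards \cite{Cannon}.
\end{proof}

\end{document}
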